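\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\prf}{\noindent{\it Proof:} }
\newcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\CT}{\mathrm{CT}}

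\begin{document}
\title{\bf Constructing Units in Class Fields of Quartic CM Fields from
Borcherds Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the CM values of Siegel modular functions with divisors on
Humbert surfaces contain a subgroup of finite index in the unit group of every
finite anticyclotomic extension of the reflex field. This carries a classical
property of elliptic units over to all non-biquadratic quartic CM fields.
\end{abstract}

\section{Introduction}

Let $E\subset\Qb$ be a quartic CM field which is not biquadratic, and let $F$
be its real quadratic subfield. Then $E$ is the reflex field of a principally
polarized abelian surface $A$ over $\Qb$ with complex multiplication. The values
of Siegel modular functions at $A$ lie in abelian extensions of $E$ \cite{Sh}.

Over an imaginary quadratic field, the CM values of modular units give
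subgroups of finite index in the unit groups of abelian extensions
(Siegel, Ramachandra \cite{Ra}, Robert \cite{Ro}). In genus two there are no
non-constant modular units, by Koecher's principle. We call a non-zero
Siegel modular function, of any level and defined over a cyclotomic field, a
{\it Humbert function} if its divisor is supported on Humbert surfaces.
Quotients of even theta constants and Borcherds products are examples. Fix a
compatible system of level structures on $A$ and let $y$ be the resulting
point. The values $\Psi(y)$ of the Humbert functions whose divisor avoids $y$
form a subgroup $\cU\subset\Qb^*$. An abelian extension of $E$ is
{\it anticyclotomic} if the ideles of $F$ act trivially on it. We prove:

\begin{theorem}\label{units}
Let $H$ be a finite anticyclotomic extension of $E$. Then $\cU\cap\cO_H^*$ has
finite index in $\cO_H^*$. In other words, every unit of $H$ has a power which
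is the value at $y$ of a Humbert function.
\end{theorem}

The problem of constructing units in this way was taken up by de Shalit and
Goren \cite{dSG}, who studied CM values of quotients of theta constants. The
difficulty is that $A$ meets Humbert surfaces modulo primes, and these primes
can occur in the values. Goren and Lauter \cite{GL} bounded the primes and so
obtained $S$-units. Formulas for the norms of CM values of Borcherds products,
in the style of Gross and Zagier \cite{GZ}, were proved in \cite{BY},
\cite{BKY} and \cite{AGHM}. These results do not decide whether one can cancel
all the primes and still keep a group of full rank, and we know of no earlier
result that does. Theorem \ref{units} is an existence theorem: it gives no
closed formula for the functions.

Our method is to differentiate a hypothetical relation. If there were too few
units, a combination of archimedean logarithms of CM values would be determined
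by their valuations. The logarithms are integrals of Hilbert theta series,
while the valuations are coefficients of formal holomorphic Fourier series. We
show that such a relation makes a theta series the $\bar\partial$-derivative of
an automorphic form, which is impossible. No intersection multiplicity has to
be computed, so ramified primes and non-maximal orders need no special
treatment. The link between CM values and $\bar\partial$-primitives of weight
one forms appears in \cite{DL} and \cite{Eh} over $\Q$, and in \cite{Li} for
Hilbert modular forms. The use of torsion points to prove convergence of a
formal series is an idea of \cite{BR}.

\medskip
The paper is organized as follows. Chapter 2 collects the facts we need about
Humbert surfaces, Borcherds products and CM points. Chapter 3 contains a
rigidity theorem for Fourier series whose restrictions to the diagonal are
modular. In chapter 4 we express logarithms and valuations of CM values through
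such series. There $\cU_\chi$ is the $\chi$-part of $\cU\otimes\C$, the linear
forms $\log_1,\log_2$ belong to the two archimedean places of $E$, and $w$ runs
through one place of $\Qb$ above each prime of $E$. Our main result is:

\begin{theorem} {\bf (INDEPENDENCE OF LOGARITHMS AND VALUATIONS)}:\\
Let $\chi$ be an anticyclotomic character which remains non-trivial over the
Galois closure of $E$. Assume that
$\lambda_1\log_1+\lambda_2\log_2=\sum_w\lambda_w\ord_w$ on $\cU_\chi$, with
complex coefficients.\\
{\bf Then:} $\lambda_1=\lambda_2=0$.
\end{theorem}

Both theorems are proved in chapter 5. Chapter 6 gives three examples: Hilbert
class fields, the field $\Q(\zeta_5)$, and a version for Hilbert modular
functions. Chapter 7 lists what remains open.

\section{Humbert Surfaces and Borcherds Products}

\subsection{Special Endomorphisms}

The self-adjoint endomorphisms $x$ of trace zero of a four-dimensional
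symplectic space form a five-dimensional quadratic space $V$, with $x^2=Q(x)$.
Conjugation identifies $\mathrm{GSp}_4$ with $\mathrm{GSpin}(V)$. Given a
self-dual lattice in the symplectic space, put
$$L_\mu=\{x\in V\mid x+\mu\ \text{is integral}\},\qquad\mu\in\{0,\tfrac12\}.$$
Then $L=L_0$ is the sum of two hyperbolic planes and $(\Z,r^2)$, and the
$L_\mu$ are the two cosets of $L$ in its dual $L^\vee$.

We apply this to $H_1(\iota A,\Q)$ for an embedding $\iota:\Qb\to\C$, and to the
adelic Tate module of $A$. This gives a space $V_\iota$ of signature $(3,2)$,
and $\hat L\subset V_f=V_\iota\otimes\A_f$. For any principally polarized
abelian surface $A'$, let $V(A')\subset\End(A')\otimes\Q$ be the positive
definite space of Rosati-symmetric elements of trace zero.

For $N\ge3$ let $\cA_N$ be the moduli scheme over $\Z[1/N]$ of principally
polarized abelian surfaces $A'$ with a symplectic similitude
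$A[N](\Qb)\cong A'[N]$. We take $y=(A,\mathrm{id})$. Humbert functions are
rational functions on the $\Q$-schemes $\cA_{N,\Q}$. We use the following
facts.

\medskip\noindent
(1) $\cA_N$ is smooth over $\Z[1/N,\zeta_N]$ with geometrically irreducible
fibers \cite{FC}. The group $\mathrm{GSp}_4(\A_f)$ acts on the tower
$(\cA_{N,\Q})$ and preserves Humbert functions. Hence $\cU$ does not change if
we replace $A$ by an isogenous principally polarized surface, provided the
isogeny respects the polarizations up to a scalar.

\noindent
(2) For each $\iota$, the complex points of $\cA_N$ are the double cosets
$[z,g]$, where $z$ is an oriented negative plane in $V_\iota\otimes\R$ and
$g\in\mathrm{GSpin}(V_f)$. We write $\iota y=[z_\iota,1]$.

\noindent
(3) Let $N>1$ be odd. Let $S_N$ be the space of functions on $V_f$ which are
supported on $N^{-1}\hat L^\vee$ and invariant under $N\hat L$. For $m>0$ and
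$\varphi\in S_N$ with rational values there is a $\Q$-divisor $Z(m,\varphi)$ on
$\cA_{N^2}$, linear in $\varphi$ (compare \cite{KR}). Suppose that $\varphi$ is
the characteristic function of $\hat L_\mu$ away from $N$, times a function
$\varphi_N$ at the primes dividing $N$. On the formal deformation space of a
geometric point $A'$ one then has
$$Z(m,\varphi)=\sum\varphi_N(x)\,Z(x+\mu).$$
The sum runs over the $x\in V(A')$ with $Q(x)=m$ and $x+\mu\in\End(A')[1/N]$,
and $Z(x+\mu)$ is the locus to which $x+\mu$ deforms. This locus is cut out by
one non-zero equation: adding a large integer to a symmetric endomorphism gives
a polarization, to which \cite[Theorem 2.3.3]{Oo} applies. Over $\C$ the
locus is the Humbert surface $z\perp x$.

\subsection{Borcherds Products}

Write $\tau=u+iv\in\HH$ and $q=e^{2\pi i\tau}$. The group $\mathrm{Mp}_2(\Z)$
acts on spaces of Schwartz functions by the Weil representation. A function
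$\Theta(\tau;\varphi)$, linear in $\varphi$, is {\it modular of weight $k$} if
$$\Theta(\gamma\tau;\gamma\varphi)=(c\tau+d)^k\,\Theta(\tau;\varphi).$$
We normalize all Weil representations so that theta series are modular in this
sense. For instance the Siegel theta function
$$\Theta_{z,g}(\tau;\varphi)=v\sum_{x\in V_\iota}\varphi(g^{-1}x)\,
e^{4\pi vQ(x_z)}q^{Q(x)}$$
has weight $1/2$, where $x_z$ is the projection of $x$ to $z$.

Let $M_N$ be the space of holomorphic maps $f=\sum_{m\gg-\infty}f_mq^m$ from
$\HH$ to $S_N$ with $f(\gamma\tau)=(c\tau+d)^{-1/2}\gamma f(\tau)$. We put
$\langle f,\Theta\rangle=\Theta(\tau;f(\tau))$ and write $\CT$ for the constant
term of a $q$-series.

\medskip\noindent
(4) $M_N$ is spanned by forms with rational coefficients \cite{McG}.

\noindent
(5) Let $G$ be a formal Laurent series in a root of $q$, with coefficients in
$S_N^*$, which satisfies the transformation law for $\tau\mapsto\tau+1$. If
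$\CT\langle f,G\rangle=0$ for all $f\in M_N$, then $G$ converges on $\HH$ and is
modular of weight $5/2$. This is Serre duality in the form
\cite[Theorem 3.1]{Bo2}, applied to $\Delta^kG$ with $k$ large.

\noindent
(6) (\cite[Theorem 13.3]{Bo1}, \cite[\S1]{Ku}) Let $f\in M_N$ have rational
coefficients and $f_0(0)=0$. Then there is
$\Psi_f\in\Q(\cA_{N^2})^*\otimes\Q$ whose divisor on the generic fiber is
$Z(f)=\sum_{m>0}Z(m,f_{-m})$. If $f_{-Q(x)}(g^{-1}x)=0$ for all $x\in V_\iota$
orthogonal to $z$, then
$$\log|\Psi_f([z,g])|=\kappa\int^{\rm reg}\langle f,\Theta_{z,g}\rangle\,
\frac{du\,dv}{v^2}+\mathrm{const}.$$
Here $\kappa\ne0$ is an absolute constant, and const depends only on the
connected component. The regularized integral is obtained by inserting
$v^{-s}$, integrating over the standard fundamental domain truncated at height
$v_0$, letting $v_0\to\infty$, and taking the constant term at $s=0$.

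\medskip
The references give (6) over $\C$ and with a unitary character. The character
has finite order, since congruence subgroups of $\mathrm{Sp}_4(\Z)$ have finite
abelianization. The function descends by Hilbert's Theorem 90, because $Z(f)$
is defined over $\Q$ and invertible functions on $\cA_{N^2,\C}$ are locally
constant.

\subsection{CM Points}

Let $K=\End(A)\otimes\Q$. It is a quartic CM field; let $K_0$ be its real
subfield. The reflex field $E$ is spanned by the numbers
$\det(k\,|\,\mathrm{Lie}\,A)$ with $k\in K$. The space $V_0=V(A)$ is the line of
elements of trace zero in $K_0$. Let $W_\iota\subset V_\iota$ and
$W_f\subset V_f$ be its orthogonal complements.

Let $T$ be the torus over $\Q$ of elements of $E$ with norm one to $F$. The
group $[T]=T(\Q)\backslash T(\A_f)$ is profinite. By class field theory and
Hilbert's Theorem 90, the map $s\mapsto s/\bar s$ on ideles induces a surjection
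$$G_E=\mathrm{Gal}(\Qb/E)\longrightarrow[T],\qquad\sigma\mapsto h_\sigma.$$
The anticyclotomic characters of $G_E$ are the characters of $[T]$.

\begin{lemma}\label{cm}
(a) The operators $[k]:x\mapsto kx\bar k$ on
$\Q\oplus V_\iota=K_0\oplus W_\iota$ span the algebra $K_0\times E$, with
$[k]=(k\bar k,\det(k\,|\,\mathrm{Lie}\,A))$. Thus $W_\iota$ is a line over $E$.
On it $Q=\Tr Q_F$, for a unique form $Q_F$ with values in $F$ and
$Q_F(ex)=e\bar e\,Q_F(x)$.\\
(b) The plane $z_\iota$ is the summand of $W_\iota\otimes\R$ belonging to the
real place $\iota|_F$.\\
(c) For one of the two normalizations of the Artin map, which we adopt, one has
$\iota\sigma y=[z_\iota,g_\sigma]$ for $\sigma\in G_E$. Here $g_\sigma$ acts
trivially on $V_0$, and on $W_f$ by a representative of $h_\sigma$.
\end{lemma}

\prf The self-adjoint endomorphisms form $\Lambda^2H_1$, on which $[k]$ acts as
$\Lambda^2k$. Its eigenvalues are the two conjugates of $k\bar k$ and the four
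conjugates of $\det(k\,|\,\mathrm{Lie}\,A)$. The adjoint of $[k]$ is $[\bar k]$.
This gives (a). The plane $z_\iota$ consists of the elements which are
antilinear on $\mathrm{Lie}(\iota A)$. They exchange the two eigenlines of $K$,
so $[k]$ multiplies them by $\iota\det(k\,|\,\mathrm{Lie}\,A)$. This gives (b).
By the main theorem of complex multiplication \cite[Theorem 18.6]{Sh},
$g_\sigma$ is the reflex norm of an idele $s$ belonging to $\sigma$. One has
$g_\sigma\bar g_\sigma=\Nm_{E/\Q}(s)$, and the type norm of $g_\sigma$ is
$\Nm_{E/\Q}(s)\,s/\bar s$. This gives (c). \qed

By (c) and (1), the group $\cU$ is stable under $G_E$.

\section{Theta Series and Rigidity of Fourier Expansions}

From now on $\chi$ is a character of $[T]$ which is non-trivial on
$G_{\tilde E}$, where $\tilde E$ is the Galois closure of $E$. Choose embeddings
$\iota_1,\iota_2:\Qb\to\C$ inducing the two real places of $F$. For $t\in F$ and
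$\tau=(\tau_1,\tau_2)\in\HH^2$ put $t_j=\iota_j(t)$ and
$q^t=e^{2\pi i(t_1\tau_1+t_2\tau_2)}$.

The group $\mathrm{SL}_2(F\otimes\A_f)$ acts on the Schwartz functions on $W_f$
by the Weil representation of $Q_F$ \cite{We}. On $\mathrm{SL}_2(\Z)$ this is
the Weil representation of $Q$. For $j=1,2$ define
$$a_j(t,\varphi)=\int_{[T]}\bar\chi(h)\sum_{x\in W_{\iota_j},\ Q_F(x)=t}
\varphi(h^{-1}x)\,dh .$$
Since $\chi\ne1$ this vanishes for $t=0$. So it is supported on the $t$ with
$t_j<0<t_{3-j}$. Put
$$\theta_j(\tau;\varphi)=v_j\sum_ta_j(t,\varphi)\,e^{4\pi t_jv_j}q^t,\qquad
\eta_j(\tau;\varphi)=-\sum_ta_j(t,\varphi)\,q^t\int_{v_j}^\infty
e^{4\pi t_js}\,\frac{ds}s .$$
The theta series $\theta_j$ is modular for $\mathrm{SL}_2(F)$, of weight $-1$ in
$\tau_j$ and weight $1$ in the other variable. It decreases exponentially at
every cusp. The lowering operators $D_j=-2iv_j^2\,\partial/\partial\bar\tau_j$
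satisfy
$$D_j\eta_j=\theta_j,\qquad D_{3-j}\eta_j=0.$$
The term of index $t$ in $\eta_j$ is bounded by
\begin{equation}\label{etabound}
|a_j(t,\varphi)|\,(|t_j|v_j)^{-1}e^{-2\pi(|t_1|v_1+|t_2|v_2)}.
\end{equation}

We will vary the level only at a set $\Sigma$ of auxiliary primes. Put
$P_0=V_0\cap\End(A)$ and $P_\ell=W_\ell\cap L_\ell$. Choose an even integer $C$
such that, for all $\ell\nmid C$, both $E$ and $\chi$ are unramified above
$\ell$, the lattice $P_\ell$ is stable under $\cO_E$, and
$L_\ell=P_{0,\ell}\oplus P_\ell$. We may replace $C$ by a power at any time.

Let $\Sigma$ be the set of primes $\ell\nmid C$ which split completely in $E$
and for which $\chi$ is non-trivial on the Frobenius of every prime above
$\ell$. The conjugates of $\chi|_{G_{\tilde E}}$ are non-trivial and have the
form $\chi^{\pm1},\chi'^{\pm1}$. A group is not the union of two proper
subgroups, so $\Sigma\ne\emptyset$ by Chebotarev's theorem. Fix
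$\ell_0\in\Sigma$. By the same theorem, for large $Y$ the interval $[Y,2Y]$
contains more than $\sqrt Y$ primes $\ell\in\Sigma$ with
$\ell\equiv\ell_0\bmod C$.

Let $R\subset\Q$ be obtained by inverting the primes in $\Sigma$. Let
$\mathfrak A$ be the group of totally positive units of $\cO_F\otimes R$ which
are congruent to $1$ modulo $C$. Let $\cS$ be the space of Schwartz functions on
the $\Sigma$-part of $W_f$, and let $\varphi^\circ\in\cS$ be the characteristic
function of $\prod_\Sigma P_\ell$. The $\Sigma$-part $\mathbf G$ of
$\mathrm{SL}_2(F\otimes\A_f)$ acts on $\cS$, and its standard maximal compact
subgroup $\mathbf K$ fixes $\varphi^\circ$. The upper unipotent matrices $n(b)$
and the matrices $m(a)=\mathrm{diag}(a,a^{-1})$ act by
$$n(b)\varphi(x)=\psi(\Tr bQ_F(x))\,\varphi(x),\qquad
m(a)\varphi(x)=|a|\,\varphi(ax),$$
where $\psi$ is an additive character of conductor $\prod_\Sigma\Z_\ell$.

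Away from $\Sigma$ we use only finitely many functions. For
$\rho\in P_0^\vee/P_0$ let $\varphi_{\mu,\rho}$ be the characteristic function
of $\{x\in W_f\mid x+\rho\in\hat L_\mu\}$, taken away from $\Sigma$. There one
has
$$1_{\hat L_\mu}=\sum_\rho\varphi_{\mu,\rho}\otimes1_{\rho+\hat P_0}.$$
The space $J=\C[L^\vee/L]\otimes\C[P_0^\vee/P_0]^*$ is a unitary representation
of $\mathrm{SL}_2(\Z)$, with basis $e_{\mu,\rho}$. The formula above shows that
$e_{\mu,\rho}\mapsto\varphi_{\mu,\rho}$ is equivariant. Through this map we
regard $a_j$, $\theta_j$ and $\eta_j$ as linear forms on $J\otimes\cS$, or as
linear maps $\cS\to J^*$.

\begin{definition}
A family of linear maps $b(t,\cdot):\cS\to J^*$, indexed by $t\in F$, is
admissible if:\\
(A1) $b(t,\varphi)$ vanishes unless $Ct\in\cO_F\otimes R$, and it depends only
on the restriction of $\varphi$ to the set $Q_F=t$.\\
(A2) $b(t,\varphi(a\,\cdot))=b(a^2t,\varphi)$ for all $a\in\mathfrak A$.
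\end{definition}

After replacing $C$ by a power, $a_1$ and $a_2$ are admissible.

\begin{theorem}\label{rigid}
Let $b$ be admissible and supported on the totally positive $t$. Form the formal
series $B=\sum_tb(t,\cdot)q^t$, and let $\eta=\lambda_1\eta_1+\lambda_2\eta_2$.
Assume that for every $\varphi\in\cS$ the diagonal series
$$\sum_mb_m(\varphi)q^m,\qquad b_m(\varphi)=\sum_{\Tr t=m}b(t,\varphi),$$
converges on $\HH$. Assume also that on the diagonal $\Phi=\eta+B$ is modular of
weight two for $\mathrm{SL}_2(\Z)$.\\
{\bf Then:} $\lambda_1\theta_1$ and $\lambda_2\theta_2$ vanish on
$J\otimes\varphi^\circ$.
\end{theorem}

No growth condition is imposed on $b$. So we first have to prove:

\begin{lemma}\label{conv}
Under these assumptions $B(\tau;g\varphi^\circ)$ converges absolutely on $\HH^2$
for every $g\in\mathbf G$.
\end{lemma}

\prf Let $\fa$ be a fractional ideal of $F$ supported above $\Sigma$, generated
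by an idele $a$, and put $\varphi_\fa=\varphi^\circ(a\,\cdot)$. By the Iwasawa
decomposition $g\varphi^\circ=\Nm\fa^{-1}n(x)\varphi_\fa$ for some $x$, where
$\fa^{-1}$ is generated by the bottom row of $g$. So (A1) gives
\begin{equation}\label{iwa}
\|b(t,g\varphi^\circ)\|=\Nm\fa^{-1}\|b(t,\varphi_\fa)\|,
\end{equation}
and this vanishes unless $t\in C^{-1}\fa^{-2}$. Define
$$\beta(X)=\max\Big(1,\ \sup\big\{\|b(t,\varphi_\fa)\|\ \big|\
\sqrt{\Nm t}\;\Nm\fa\le X\big\}\Big).$$
By (A2) we have $b(t,\varphi_{\alpha\fa})=b(\alpha^2t,\varphi_\fa)$ for
$\alpha\in\mathfrak A$. The ray class group modulo $C$ is finite, and
$\mathfrak A\cap\cO_F^*$ has finite index in $\cO_F^*$. Hence there are finitely
many ideals $\fa_i$ such that each coefficient in the definition of $\beta(X)$
equals some $b(t,\varphi_{\fa_i})$ with $\Tr t\le cX$. In particular $\beta(X)$
is finite. Here and below $c$ denotes positive integers which may change from
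line to line and do not depend on $X$, $Y$ or $\ell$. It is enough to show that
$\log\beta(X)=O(X^{1/4})$.

\medskip\noindent
{\it Step 1: a bound on the diagonal.} Let $\ell\in\Sigma$ be large, with
$\ell\equiv\ell_0\bmod C$, so that $\alpha=\ell/\ell_0\in\mathfrak A$. Choose
ideles $\alpha_i$ generating the $\fa_i$ and put
$$\Omega=\bigcup_i\mathbf K\,m(\alpha\alpha_i)\varphi^\circ,\qquad
S=\max_{\varphi\in\Omega}\ \sup_{\tau\in\HH}\ v\,\|\Phi(\tau,\tau;\varphi)\|.$$
The set $\Omega$ is finite and stable under $\mathrm{SL}_2(\Z)$, and $J$ is
unitary. So the supremum may be taken over $v\ge\sqrt3/2$, and $S$ is finite.

For the elements of $\Omega$, the ideals in (\ref{iwa}) satisfy
$(c\ell)\subset\fa\subset(c\ell)^{-1}$. Hence $\Nm\fa^{\pm1}\le c\ell^2$, and
all exponents $t$ lie in $(c\ell^2)^{-1}\cO_F$. As $[T]$ is compact, the vectors
which contribute to $a_j(t,\varphi)$ lie in $(c\ell)^{-1}$ times a fixed
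lattice. Also $|t_j|^{-1}\le c\ell^4|t_{3-j}|$. Therefore (\ref{etabound}) gives
$$v\,\|\eta(\tau,\tau;\varphi)\|\le\ell^c\max(1,v^{-c}).$$
Computing the Fourier coefficients of $B=\Phi-\eta$ at height $v=1/(1+m)$, we
find
\begin{equation}\label{coef}
\|b_m(\varphi)\|\le c\,(1+m)^c\,(S+\ell^c)\qquad(\varphi\in\Omega).
\end{equation}

Now estimate $v\sum_m\|b_m(\varphi)\|e^{-2\pi mv}$ for $v\ge\sqrt3/2$. The
exponents $m$ lie in $(c\ell^2)^{-1}\Z$. By (\ref{coef}), the terms with
$m>3\log\ell$ contribute at most $c\ell^{-1}(S+\ell^c)$. By (\ref{iwa}), the
others contribute at most $\ell^c\beta(c\ell^2\log\ell)$. For large $\ell$ we
have $c\ell^{-1}\le1/2$, and we obtain
\begin{equation}\label{sup}
S\le\ell^c\,\beta(c\ell^2\log\ell).
\end{equation}

\noindent
{\it Step 2: values at roots of unity.} The $t$ with
$b(t,\varphi_{\fa_i})\ne0$ lie in a fixed lattice. Let $\delta$ generate the
elements of trace zero in it. Its totally positive elements of a given trace $n$
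have the form $t_*+k\delta$ with $0\le k\le cn$. Consider the polynomial
$$P(z)=\sum_kb(t_*+k\delta,\varphi_{\fa_i})\,z^k,$$
which does not depend on $\ell$. For $x\in\cO_F\otimes\Z_\ell$ the function
$\varphi=n(x)m(\alpha\alpha_i)\varphi^\circ$ lies in $\Omega$. By (A1) and (A2),
$$\|b_{n/\alpha^2}(\varphi)\|=\Nm(\alpha\fa_i)^{-1}\,\|P(\zeta)\|,\qquad
\zeta=\psi(\Tr x\delta/\alpha^2).$$
For large $\ell$, every $\ell^2$-th root of unity occurs as $\zeta$. So
(\ref{coef}) and (\ref{sup}) give
\begin{equation}\label{roots}
\|P(\zeta)\|\le(1+n)^c\,\ell^c\,\beta(c\ell^2\log\ell)
\qquad\text{whenever }\zeta^{\ell^2}=1.
\end{equation}

\noindent
{\it Step 3: interpolation.} Take $r=\lceil\sqrt Y\rceil$ such primes $\ell$ in
$[Y,2Y]$, and put $p_\ell(z)=(z^{\ell^2}-1)/(z^\ell-1)$. The product of the
$p_\ell$ has simple roots, and their number lies between $rY^2/2$ and $4rY^2$.
Let $\zeta$ be a root of $p_\ell$. For $|z|=1$ and $\ell'\ne\ell$ we have
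$$|p_{\ell'}(z)|\le2Y,\quad\Big|\frac{p_\ell(z)}{z-\zeta}\Big|\le(2Y)^3,\quad
|p_\ell'(\zeta)|\ge1,\quad|p_{\ell'}(\zeta)|\ge(2Y)^{-2}.$$
So the Lagrange polynomials for these nodes are bounded by $(2Y)^{3r}$ on the
unit circle. If $n\le Y^{5/2}/c$, the degree of $P$ is less than the number of
nodes. Then (\ref{roots}) bounds $P$ on the circle, and hence bounds its
coefficients. This proves
$$\beta(Y^{5/2}/c)\le e^{c\sqrt Y\log Y}\,\beta(cY^2\log Y).$$
Consequently $\beta(X)\le e^{X^{1/4}}\beta(X/2)$ for large $X$. Iterating, we
get $\log\beta(X)=O(X^{1/4})$. \qed

\noindent{\bf Proof of Theorem \ref{rigid}:} Let $\cS^\circ$ be the span of
$\mathbf G\varphi^\circ$. By the lemma, $\Phi$ is a smooth function on $\HH^2$
with values in the dual of $J\otimes\cS^\circ$, and $D_j\Phi=\lambda_j\theta_j$.
Condition (A2) for $a_1$, $a_2$ and $b$ gives
\begin{equation}\label{scale}
\Phi(a^2\tau;\xi\otimes m(a)\varphi)=\Nm a^{-1}\,\Phi(\tau;\xi\otimes\varphi)
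\qquad(a\in\mathfrak A).
\end{equation}
Let $\omega=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and put
$$\Phi'(\tau;\xi\otimes\varphi)=(\tau_1\tau_2)^{-1}
\Phi(\omega\tau;\omega\xi\otimes\omega\varphi)-\Phi(\tau;\xi\otimes\varphi).$$
Since the $\theta_j$ are modular, $D_1\Phi'=D_2\Phi'=0$. So $\Phi'$ is
holomorphic, and by assumption it vanishes on the diagonal. It satisfies
(\ref{scale}) too, because $\omega m(a)=m(a^{-1})\omega$. Hence it vanishes
wherever $\tau_1/\tau_2=(\iota_1a/\iota_2a)^2$ with $a\in\mathfrak A$. The
primes of $\Sigma$ split in $F$, so these ratios form a subgroup of $\R_{>0}$ of
infinite rank. Such a subgroup is dense. Therefore $\Phi'=0$.

Thus the space of functions $\Phi(\cdot\,;\xi\otimes\varphi^\circ)$, $\xi\in J$,
is stable under $\omega$ in weight $(1,1)$. By (A1), each of these functions is
fixed by $n(b)$ for $b\in C\cO_F$. So it is also fixed by
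$\omega n(b)\omega^{-1}$. Since $\cO_F^*$ is infinite, these upper and lower
unipotent matrices generate a subgroup of finite index in
$\mathrm{SL}_2(\cO_F)$ (\cite{Va}, \cite{Lie}). Fix $\xi$, let $\varphi$ be the
Schwartz function on $W_f$ given by $\xi\otimes\varphi^\circ$, and omit it from
the notation. Then $\Phi$, $\theta_1$ and $\theta_2$ are automorphic for some
torsion-free subgroup $\Gamma$ of finite index.

For $\gamma\in\mathrm{SL}_2(F)$ the function
$\Phi|\gamma-\eta(\cdot\,;\gamma^{-1}\varphi)$ is holomorphic on $\HH^2$. It is
invariant under a lattice of translations and under a subgroup of finite index
in the squares of units. By the G\"otzky--Koecher principle \cite[I.4]{Fr} it is
holomorphic at infinity. So $\Phi$ is bounded in the coordinates of every cusp.

The form
$$\Phi\;\overline{\theta_1}\;v_1^{-1}v_2^{-1}\,
d\tau_1\wedge d\tau_2\wedge d\bar\tau_2$$
is $\Gamma$-invariant and decreases exponentially at the cusps. The function
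$\overline{\theta_1}/v_1$ is holomorphic in $\tau_1$. So the differential of the
form is a non-zero constant times
$$\lambda_1|\theta_1|^2v_1^{-3}v_2^{-1}\,du_1\,dv_1\,du_2\,dv_2.$$
Stokes' theorem on $\Gamma\backslash\HH^2$ gives $\lambda_1\theta_1=0$. In the
same way $\lambda_2\theta_2=0$. \qed

\section{Theory of CM Values}

\subsection{Logarithms}

Let $e_\chi=\int_{G_E}\bar\chi(\sigma)\,\sigma\,d\sigma$ be the projector to the
$\chi$-part of $\Qb^*\otimes\C$, and put $\cU_\chi=e_\chi(\cU\otimes\C)$. We
extend $\log_j=\log|\iota_j(\cdot)|$ and the valuations $\ord_w$ linearly.

In this chapter $N$ runs through the products of primes in $\Sigma$. The union
of the $S_N$ is $\C[L^\vee/L]\otimes\cS\otimes\cS_0$, where $\cS_0$ is the space
of Schwartz functions on the $\Sigma$-part of $V_0\otimes\A_f$. The unary theta
series
$$\vartheta_\rho(\tau;\varphi_0)=\sum_{x\in\rho+P_0\otimes R}
\varphi_0(x)\,q^{Q(x)}\qquad(\varphi_0\in\cS_0)$$
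are the components of a modular form $\vartheta$ of weight $1/2$. For a series
$\Phi$ as in chapter 3 we define a linear form on the $S_N$ by
$$(\Phi\vartheta)(\tau;1_{L_\mu}\otimes\varphi\otimes\varphi_0)=
\sum_\rho\Phi(\tau,\tau;e_{\mu,\rho}\otimes\varphi)\,
\vartheta_\rho(\tau;\varphi_0).$$

Call $f\in M_N$ {\it proper} if its coefficients have rational values and vanish
on $V_0$. Then $f_0(0)=0$ and $Z(f)$ avoids $y$. So we get an element
$$U(f)=e_\chi\Psi_f(y)\in\cU_\chi .$$
The Galois group of $E(\zeta_{N^2})/E$ is generated by inertia groups above $N$,
where $\chi$ is unramified. Therefore
\begin{equation}\label{kill}
\int_{G_E}\bar\chi(\sigma)\,k(\sigma)\,d\sigma=0\qquad
\text{if $k(\sigma)$ depends only on $\sigma(\zeta_{N^2})$.}
\end{equation}
In particular $U(f)$ does not depend on the choice of $\Psi_f$.

\begin{proposition}\label{log}
For proper $f$ one has
$\displaystyle\log_jU(f)=\kappa\int^{\rm reg}\langle f,\theta_j\vartheta\rangle\,
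\frac{du\,dv}{v^2}$.
\end{proposition}

\prf The vectors of $V_{\iota_j}$ orthogonal to $z_{\iota_j}$ are those of
$V_0$, and $g_\sigma$ fixes them. So (6) applies at
$\iota_j\sigma y=[z_{\iota_j},g_\sigma]$. Multiply by $\bar\chi(\sigma)$ and
integrate over $G_E$, which amounts to a finite sum. The constants disappear by
(\ref{kill}). By Lemma \ref{cm} the Siegel theta functions add up to
$\theta_j\vartheta$. \qed

\subsection{Valuations}

If $w$ lies above $\Sigma$, then $\chi$ is non-trivial on its decomposition
group, so $\ord_w=0$ on $\cU_\chi$. For the other places we have:

\begin{proposition}\label{val}
After replacing $C$ by a power, the following holds. For every finite place $w$
of $\Qb$ not above $\Sigma$ there is an admissible family $b_w$, supported on
the totally positive $t$, whose series $B_w$ satisfies
$$\ord_wU(f)=\CT\langle f,B_w\vartheta\rangle\qquad\text{for all proper }f.$$
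The series $B_w\vartheta$ satisfies the transformation law for
$\tau\mapsto\tau+1$. For fixed $t$ and $\varphi$, the coefficient
$b_w(t,\varphi)$ vanishes outside finitely many residue characteristics.
\end{proposition}

\prf By \cite{ST}, the surface $A$ extends, with its polarization and its
endomorphisms, over the ring of integers of a number field. Let $A_w$ be its
reduction at $w$. The operators $[k]$ act on $\Q\oplus V(A_w)$, compatibly with
the injections $V(A_w)\otimes\Q_\ell\to V_\ell$ for $\ell\in\Sigma$. By Lemma
\ref{cm}(a) we get $V(A_w)=V_0\oplus W_w$, where $W_w$ is a vector space over
$E$, possibly zero. Since $Q$ is positive definite, $Q_F$ is totally positive
definite on $W_w$.

Let $\cO_w\subset\Qb$ be the valuation ring. For a symmetric
$x\in\End(A_w)\otimes R$, let $\nu_w(x)$ be the supremum of the numbers
$\ord_w(\pi)$ such that $x$ lifts to $\End(A_{\cO_w/\pi})\otimes R$. It is
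finite if $x\notin K_0$. Put $\nu_w(x)=0$ if $x\notin\End(A_w)\otimes R$. The
function $\nu_w$ is invariant under translation by $P_0\otimes R$. For $t\ne0$
define the finite sum
$$b'_w(t,e_{\mu,\rho}\otimes\varphi)=\sum_{x\in W_w,\ Q_F(x)=t}
\nu_w(x+\rho+\mu)\,\varphi(x),$$
and let $B'_w$ be the corresponding series.

The operators $[k]$ with $k\in\End(A)$ preserve the symmetric endomorphisms of
$A$ over every base. They span an order in $K_0\times E$ which does not depend
on $w$. Its localization at $\ell\nmid C$ contains $0\times\cO_{E,\ell}$,
provided $C$ was chosen from the start to be divisible by the index of this
order. We assume this, so that the order contains $0\times C\cO_E$. For
$a\in\mathfrak A$, both $(1,a)$ and $(1,a^{-1})$ then lie in the order tensored
with $R$. Hence
$$\nu_w(ax+\rho+\mu)=\nu_w(x+\rho+\mu),$$
which is (A2). If $\nu_w(x+\rho+\mu)\ne0$, then
$C\cO_Fx\subset\End(A_w)\otimes R$. So $2C^2Q_F(x)$ lies in the inverse
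different of $F$ tensored with $R$. This gives (A1) for a fixed power of $C$.
Moreover, if $x'\in V(A_w)$ and $x'+\mu\in\End(A_w)\otimes R$, then
$Q(x')-\mu^2=(x'+\mu)(x'-\mu)\in R$. This gives the law for $\tau\mapsto\tau+1$.

By (1), the divisor of $\Psi_f$ on $\cA_{N^2}$ is $Z(f)$ plus a combination of
fibers over $\Z[1/N,\zeta_{N^2}]$. Pull it back to the $\cO_w$-valued point $y$.
The branch $Z(x'+\mu)$ in (3) contributes $\nu_w(x'+\mu)$. Vectors $x'\in V_0$
do not occur, since $f$ is proper. So
$$\ord_w\Psi_f(y)=\CT\langle f,B'_w\vartheta\rangle+\mathrm{const},$$
where const depends only on the restriction of $w$ to $\Q(\zeta_{N^2})$. Now put
$$b_w=\int_{G_E}\bar\chi(\sigma)\,b'_{\sigma^{-1}w}\,d\sigma .$$
For a given $\varphi$, the integrand depends only on the restriction of
$\sigma^{-1}w$ to a field of definition of $A$, its endomorphisms and finitely
many torsion points. So the integral is a finite sum. The formula for
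$\ord_wU(f)$ follows from (\ref{kill}).

Finally fix $t$ and $\varphi$. A fixed multiple of every $x$ which contributes
to $b'_w(t,\varphi)$ is a symmetric endomorphism of $A_w$ of trace zero, with a
fixed square, and it does not lie in $V_0$. The scheme of endomorphisms with
these symmetry, trace and square conditions is finite and unramified over the
ring of integers. So it is \'etale outside finitely many primes, and there all
its points lift to $V_0$. \qed

\subsection{Main Theorem}

Choose one place $w$ of $\Qb$ above each prime of $E$.

\medskip\noindent
{\bf MAIN THEOREM (INDEPENDENCE OF LOGARITHMS AND VALUATIONS):}\\
{\it Let $\chi$ be an anticyclotomic character which is non-trivial on
$G_{\tilde E}$. Let $\lambda_1$, $\lambda_2$ and $\lambda_w$ be complex numbers
such that
\begin{equation}\label{rel}
\lambda_1\log_1+\lambda_2\log_2=\sum_w\lambda_w\,\ord_w
\end{equation}
holds on $\cU_\chi$. Infinitely many $\lambda_w$ may be non-zero.\\
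{\bf Then:} $\lambda_1=\lambda_2=0$.}

\medskip\noindent
{\bf VARIANT:}\\
{\it For $j=1,2$ there is a surface $A_j$, isogenous to $A$ as in (1), with the
following property. If (\ref{rel}) holds for the elements $U(f)$ formed at
$A_j$, with $f$ proper, then $\lambda_j=0$.}

\medskip
By (1) the variant implies the main theorem.

\section{Proof of the Main Theorem}

\subsection{Auxiliary Results}

\begin{lemma}\label{nonzero}
Fix $j$. After replacing $A$ by an isogenous surface as in (1), $\theta_j$ does
not vanish on $J\otimes\varphi^\circ$.
\end{lemma}

\prf Write $L=\Z e\oplus\Z e'\oplus L_1$ in $V_{\iota_j}$, where $e,e'$ is a
hyperbolic pair orthogonal to $L_1$. The orbit of $e$ under $\mathrm{Sp}_4(\Z)$
spans $V_{\iota_j}$. So we may assume that the component $e_0$ of $e$ in $V_0$
is non-zero. Its component $e_W$ in $W_{\iota_j}$ is non-zero too, because $V_0$
is definite.

The sets
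$$T_M=\{h\in T(\A_f)\mid he\in\hat\Z e+M\hat L\}$$
are compact. If $he$ is a multiple of $e$, then the factor is $1$ because $h$
fixes $e_0$, and then $h=1$ because $he_W=e_W$. So the intersection of the $T_M$
is $\{1\}$, and $T_M\subset\ker\chi$ for a sufficiently divisible $M$.

The isometry $e\mapsto e/M$, $e'\mapsto Me'$, which fixes $L_1$, lifts to
$\mathrm{GSp}_4(\Q)$. Apply the lift to $H_1(\iota_jA,\Z)$. We get an isogenous
surface whose lattice is $L'=\Z e/M\oplus\Z Me'\oplus L_1$. Choose $C$ and
$\Sigma$ for this surface. Since $e/M\in L'$, the function
$\varphi(x)=1_{\hat L'}(x+e_0/M)$ on $W_f$ comes from $J\otimes\varphi^\circ$.
The group $T(\Q)$ acts simply transitively on the vectors of $W_{\iota_j}$ with
a given non-zero value of $Q_F$. Hence
$$a_j\big(Q_F(e_W/M),\varphi\big)=\int_{T(\A_f)}\bar\chi(h)\,
1_{\hat L'}(h^{-1}e/M)\,dh .$$
The integrand is supported on the $h$ with $h^{-1}\in T_M$, and it equals $1$
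near $h=1$. So the integral is positive. \qed

Put $\theta=\lambda_1\theta_1+\lambda_2\theta_2$ and
$\eta=\lambda_1\eta_1+\lambda_2\eta_2$. The next argument is of the kind used in
\cite[\S3]{BF}.

\begin{lemma}\label{stokes}
For every $N$ there is a Laurent series $G$ with coefficients in $S_N^*$,
convergent on $\HH$, such that $\eta\vartheta+G$ is modular of weight $5/2$ and
$$\int^{\rm reg}\langle f,\theta\vartheta\rangle\,\frac{du\,dv}{v^2}
=\CT\langle f,G\rangle\qquad\text{for all }f\in M_N.$$
\end{lemma}

\prf With $D=-2iv^2\partial/\partial\bar\tau$ we have
$D(\eta\vartheta)=\theta\vartheta$. Using a cut-off function, choose a smooth
modular $\Xi_1$ of weight $5/2$ which equals $\eta\vartheta$ for $v\ge2$. Then
$\theta\vartheta-D\Xi_1$ has compact support modulo $\mathrm{SL}_2(\Z)$. On a
compact curve, the group $H^1$ of a vector bundle vanishes once we allow poles
of high order at the cusps. So Dolbeault's theorem gives
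$\theta\vartheta-D\Xi_1=D\Xi_2$, with $\Xi_2$ smooth, modular and meromorphic at
the cusp. Put $\Xi=\Xi_1+\Xi_2$ and $G=\Xi-\eta\vartheta$. Then $G$ is
holomorphic.

By Stokes' theorem, the integral over the domain truncated at height $v_0$ is
the constant Fourier coefficient of $\langle f,\Xi\rangle$ at that height. It
remains to show that the constant Fourier coefficients of
$\langle f,\eta_j\vartheta\rangle$ and $\langle f,\theta_j\vartheta\rangle$
decrease exponentially. They are sums over triples $(t,x,m)$ with $x\in V_0$,
with $m\ge-m_0$ for a fixed $m_0$, and with
$$t_{3-j}+Q(x)+m=|t_j|.$$
The number of triples with $|t_j|\le X$ is polynomial in $X$. The coefficients
$f_m$ are $O(e^{\varepsilon m})$ for every $\varepsilon>0$. Each term carries a
factor $ve^{-4\pi|t_j|v}$ or $\int_v^\infty e^{-4\pi|t_j|s}ds/s$. This proves
the claim. \qed

\begin{lemma}\label{sep}
Let $B$ be the series of an admissible family supported on the totally positive
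$t$. Assume that $B\vartheta$ converges and that $(\eta+B)\vartheta$ is modular
of weight $5/2$, on every $S_N$. Then $B$ satisfies the assumptions of Theorem
\ref{rigid}.
\end{lemma}

\prf Choose representatives $x_\rho\in P_0^\vee$. Let $\varphi_\rho\in\cS_0$ be
the characteristic function of a small compact open neighborhood of $x_\rho$.
Fix $v_0>0$. As the neighborhoods shrink, the matrix
$$\big(q^{-Q(x_\rho)}\,\vartheta_{\rho'}(\tau;\varphi_\rho)\big)_{\rho,\rho'}$$
becomes a matrix of power series in a root of $q$, and it tends to the identity
uniformly for $v\ge v_0$. Inverting it, we see that the diagonal series of $B$
converges for $v>v_0$, and $v_0$ is arbitrary. We also see that the linear forms
$\vartheta_\rho(\tau;\cdot)$ are independent at every $\tau$. So the
transformation laws of $(\eta+B)\vartheta$ and of $\vartheta$ imply that of
$\eta+B$. \qed

\subsection{Proof of the Main Theorem and the Variant}

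Fix $j$, and take for $A_j$ the surface of Lemma \ref{nonzero}. By the
definition of $\Sigma$ there is $h\in T(\Q_{\ell_0})$ with $\chi(h)\ne1$. For a
Schwartz function put $\varphi^\flat(x)=\varphi(h^{-1}x)-\varphi(x)$. This
operation commutes with the Weil representation, and it produces functions which
vanish on $V_0$. Also
$a_i(t,\varphi^\flat)=(\chi(h)-1)\,a_i(t,\varphi)$ for $i=1,2$.

Define
$$b(t,\varphi)=\frac1{\kappa\,(\chi(h)-1)}\sum_w\lambda_w\,b_w(t,\varphi^\flat),$$
where $w$ runs through the chosen places not above $\Sigma$. By Proposition
\ref{val} the sum is finite. The family $b$ is admissible, since $h$ preserves
$Q_F$ and commutes with $\mathfrak A$. Let $B$ be its series.

Let $f\in M_N$ have rational coefficients. Then $f^\flat$ is proper, of a
possibly higher level. Apply (\ref{rel}) to $U(f^\flat)$. Propositions \ref{log}
and \ref{val} give
$$\int^{\rm reg}\langle f,\theta\vartheta\rangle\,\frac{du\,dv}{v^2}
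=\CT\langle f,B\vartheta\rangle .$$
By (4) this holds for all $f\in M_N$. With $G$ as in Lemma \ref{stokes}, we get
$\CT\langle f,B\vartheta-G\rangle=0$ for all $f\in M_N$. By (5), the series
$B\vartheta-G$ converges and is modular. Hence
$$(\eta+B)\vartheta=(\eta\vartheta+G)+(B\vartheta-G)$$
is modular on every $S_N$. By Lemma \ref{sep} and Theorem \ref{rigid},
$\lambda_j\theta_j$ vanishes on $J\otimes\varphi^\circ$. By Lemma \ref{nonzero}
this forces $\lambda_j=0$. \qed

\subsection{Proof of Theorem \ref{units}}

Let $\chi$ be a character of $\mathrm{Gal}(H/E)$, and let $\cE_\chi$ be the
$\chi$-part of $\cO_H^*\otimes\C$. We claim that
$\cE_\chi\subset\cU\otimes\C$.

First let $\chi$ be trivial on $G_{\tilde E}$. Then $\cE_\chi$ is contained in
$\cO_{\tilde E}^*\otimes\C$. The field $\tilde E$ is a CM field, so each of its
units has a power in the maximal real subfield. The Galois group of $\tilde E$
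is cyclic of order four or dihedral of order eight, so this subfield is abelian
over $\Q$. Its non-zero elements are therefore values of constant Humbert
functions.

Now let $\chi$ be non-trivial on $G_{\tilde E}$, and suppose that
$\cE_\chi\cap\cU_\chi\ne\cE_\chi$. By Dirichlet's theorem the map
$(\log_1,\log_2)$ is injective on $\cE_\chi$. So there is
$(\lambda_1,\lambda_2)\ne(0,0)$ such that $\lambda_1\log_1+\lambda_2\log_2$
vanishes on $\cE_\chi\cap\cU_\chi$. This subspace is the kernel of
$$(\ord_w)_w:\cU_\chi\longrightarrow\bigoplus_w\C .$$
Hence a relation (\ref{rel}) holds on $\cU_\chi$, which contradicts the main
theorem.

Summing over $\chi$ we obtain $\cO_H^*\otimes\C\subset\cU\otimes\C$, and
therefore $\cO_H^*\otimes\Q\subset\cU\otimes\Q$. Since $\cO_H^*$ is finitely
generated, the theorem follows. \qed

\section{Examples}

\subsection{Hilbert Class Fields}

If $F$ has class number one, the ideles of $F$ act trivially on the Hilbert
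class field of $E$. We obtain:

\begin{corollary}
Suppose that $F$ has class number one and that $E$ has class number $h_E$. Then
the Hilbert class field of $E$ contains $2h_E-1$ multiplicatively independent
units which are values of Humbert functions at $y$.
\end{corollary}

For arbitrary $F$, Theorem \ref{units} applies to the subfield of the Hilbert
class field which is fixed by the ideal classes coming from $F$.

\subsection{The Field of Fifth Roots of Unity}

Let $A$ be the Jacobian of the curve $Y^2=X^5+1$. Then $E=\Q(\zeta_5)$, and
$F=\Q(\sqrt5)$ has class number one. So the ring class fields $H_n$ of the
orders $\cO_F+n\cO_E$ are anticyclotomic. For every $n\ge1$, the values of
Humbert functions at this single Jacobian contain a subgroup of finite index in
$\cO_{H_n}^*$. This includes the conductors divisible by $2$ or by the ramified
prime $5$.

\subsection{Hilbert Modular Functions}

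The point $y$ lies on the image of a Hilbert modular surface for the order
$K_0\cap\End(A)$. A Humbert function whose divisor avoids $y$ pulls back to a
non-zero function on this surface. Along its divisor the abelian surfaces have
Picard number at least three, so the divisor consists of Hirzebruch--Zagier
curves.

\begin{corollary}
Every unit in an anticyclotomic extension of $E$ has a power which is the value
at $y$ of a Hilbert modular function obtained in this way. Its divisor is
supported on Hirzebruch--Zagier curves.
\end{corollary}

\section{Further Remarks}

The proof is by duality. It does not bound the level of the functions or the
discriminants of the Humbert surfaces in their divisors, and it gives no formula
for the index. We do not claim that quotients of theta constants, as in
\cite{dSG}, are enough. We have also not treated abelian extensions which are
not anticyclotomic.

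For CM fields of higher degree one can try the same method on orthogonal Shimura
varieties, with the integral models of \cite{AGHM}. Step 3 of Lemma \ref{conv}
would then need interpolation in several variables. We have not carried this
out.

\medskip\noindent
{\bf Question:} Can one write down weakly holomorphic forms whose Borcherds
products give a subgroup of finite index in $\cO_H^*$? Is the index of such a
subgroup related to the class number of $H$, as it is for elliptic units?

\end{document}
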